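\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Abn}{\operatorname{Abn}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\D}{\Delta}

\begin{document}

\title[The real-analytic Sard conjecture in low dimensions]
{The least dimensions in which the real-analytic Sard conjecture fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a polynomial bracket-generating distribution of rank two on $\R^4$ for
which any two points are joined by a singular curve. Its endpoint maps have no regular
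values, whatever the base point. The sub-Riemannian Sard conjecture therefore fails for
real-analytic distributions in dimension four, the least possible, and it fails in every
rank $r\ge2$ and every corank at least two.

We also determine the threshold for equiregular real-analytic distributions. The
conjecture holds up to dimension five, and it fails for a polynomial distribution of
step two on $\R^6$. Finally, we give real-analytic counterexamples of rank two whose
Tanaka symbol is constant and free nilpotent.

The smooth counterexamples of Lerario--Rizzi--Tiberio and Wang--Zelenko depend on a flat
coefficient with infinitely many bumps. Ours depend on a fact of plane geometry: with
finitely many prescribed slopes, every point can be joined to the origin by an infinite
polygonal line on each edge of which the product of the coordinates has mean zero.
\end{abstract}

\maketitle

\section{Introduction}

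Let $\D\subset TM$ be a bracket-generating distribution on a connected manifold. For
$q_0\in M$, the endpoint map $\mathcal E_{q_0}$ sends a horizontal $W^{1,2}$ curve
$\gamma:[0,1]\to M$ with $\gamma(0)=q_0$ to $\gamma(1)$. Its critical points are the
\emph{singular} curves, and its critical values form the set
\[
\Abn_\D(q_0):=\{\gamma(1):\ \gamma\text{ is singular and }\gamma(0)=q_0\}.
\]
The Sard conjecture \cite[\S10.2]{Mont} predicts that this set is Lebesgue null.
Agrachev \cite[Problem~III]{Ag} asked whether it is at least different from $M$.

In the smooth category both statements are false. Lerario, Rizzi and Tiberio \cite{LRT}
found a rank-two distribution on $\R^4$ with $\Abn_\D(0)=\R^4$. Wang and Zelenko
\cite{WZ} lifted that construction to an equiregular distribution in dimension nine, and
announced an example with constant Tanaka symbol in dimension twelve. Here
\emph{equiregular} means that the spaces $\D^k(q)$ spanned by brackets of length at most
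$k$ have dimensions independent of $q$; the list of these dimensions is the growth
vector. Both papers reproduce Kupka's counterexample \cite{Kupka} by means of a flat
function, and both leave the real-analytic case open.

There was evidence for a positive answer in that case, especially in low dimension. A
strong form of the conjecture holds for analytic distributions in dimension three
\cite{BFPR}. The conjecture holds in rank three and dimension four \cite{BPR1}, and its
minimal rank version holds for analytic distributions of rank at most three \cite{BPR2}.
It also holds for Carnot groups of step two \cite{LMOPV} and for metabelian Lie groups
in rank two \cite{LLNPR}. Moreover, as explained in \cite[Appendix~B]{WZ}, the smooth
examples need a planar zero set with infinitely many branch points in a compact region,
which an analytic function cannot have.

We show that analyticity does not raise the dimension in which counterexamples first
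appear, and we find out exactly how much equiregularity adds to it.

\subsection*{The construction}

On $\R^4$ with coordinates $(t,y,w,z)$ let $\D=\spn\{X,Y\}$, where
\begin{equation}\label{eq:frame}
X=\partial_t+a(t,y)\,\partial_w+\tfrac{89}{2}\,t^{177}w^2\,\partial_z,
\qquad Y=\partial_y .
\end{equation}
The polynomial $a$ is given by the interpolation formula \eqref{eq:a} with the data
\eqref{eq:data}. We have not tried to make its degree small.

\begin{theorem}[Subsection~\ref{sec:proofA}]\label{thm:A}
The polynomial distribution \eqref{eq:frame} is bracket-generating, and any two points
of $\R^4$ are joined by a singular curve. Equivalently,
\[
\Abn_\D(q_0)=\R^4\qquad\text{for every }q_0\in\R^4 .
\]
\end{theorem}

The dimension cannot be lowered. For a rank-two distribution in dimension three,
nonconstant singular curves lie in the Martinet set, which is null \cite{BR}.

\begin{corollary}[Subsection~\ref{sec:types}]\label{cor:types}
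Let $r\ge2$ and $n\ge r+2$. There is a polynomial bracket-generating distribution of
rank $r$ on $\R^n$ for which any two points are joined by a singular curve.
\end{corollary}

The distribution \eqref{eq:frame} is not equiregular. The next two theorems say that the
conjecture holds for all equiregular real-analytic distributions in dimension $n$ if and
only if $n\le5$.

\begin{theorem}[Section~\ref{sec:six}]\label{thm:B}
For every $n\ge6$ there is a polynomial distribution on $\R^n$, with growth vector
$(n-2,n)$ at every point, such that $\Abn_\D(0)$ has nonempty interior. This remains true
if only singular curves shorter than any given $\varepsilon>0$ are allowed.
\end{theorem}

\begin{theorem}[Section~\ref{sec:five}]\label{thm:C}
If $\D$ is an equiregular real-analytic bracket-generating distribution on a manifold of
dimension at most five, then $\Abn_\D(q_0)$ is null for every $q_0$.
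\end{theorem}

Theorem~\ref{thm:C} is an elementary consequence of the abnormal equations, and several
of its cases are classical. It is included to show that Theorem~\ref{thm:B} is sharp.
Note that step two is also the least possible step.

Our last result concerns the hypotheses considered in \cite{WZ}: rank two, maximal
growth and constant symbol. They do not suffice even when analyticity is added.

\begin{theorem}[Subsection~\ref{sec:symbol}]\label{thm:D}
For every sufficiently large $m$ there are a real-analytic rank-two distribution $\D$
and a point $q_0$ such that the Tanaka symbol of $\D$ at every point is the free
nilpotent Lie algebra of step $m$ on two generators, and $\Abn_\D(q_0)$ is a
neighbourhood of $q_0$.
\end{theorem}

We do not treat corank one or Carnot groups, and we prove nothing about the minimizing
Sard conjecture. Our singular curves have corners. The distributions of
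Theorems~\ref{thm:A} and~\ref{thm:B} have corank two, so complete metrics on them have
the minimizing Sard property by a theorem of Rifford \cite{Rif}.

\subsection*{The obstacle, and the way around it}

In \cite{LRT,WZ} the multiplier of a singular curve is constant, so the curve can branch
only at the singular points of one fixed planar zero set. In \eqref{eq:frame} the
coefficient of $\partial_z$ depends on $w$, and one component $\lambda$ of the multiplier
varies. The curve can branch whenever $\lambda$ vanishes. These times are determined by
the dynamics, and analyticity does not prevent them from accumulating.

Put $s=t^{89}$. The condition for singularity will be
\[
d\lambda=-sw\,ds,\qquad \lambda\,a_y=0 .
\]
We arrange that $a_y$ vanishes on finitely many lines $y=jt$, and that motion along these
lines, apart from two auxiliary ones, projects to motion with a fixed slope in the
$(s,w)$-plane. When $\lambda=0$ the curve may move in the $y$-direction to another line,
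and so change slope. Singular curves thus arise from polygonal lines with
$\int sw\,ds=0$ on every edge. With $42$ slopes, such a line can be steered from any
point to the origin at a geometric rate. The lines $y=jt$ meet at $t=0$, so the
infinitely many changes of slope cost only finite length. This fills a hypersurface of
$\R^4$. Going out to an arbitrary point, following one arc of a parabola, and coming back
supplies the last dimension.

Switching times that accumulate geometrically are familiar from Fuller's problem
\cite{Fuller,ZB}, and Cantor families of such trajectories appear in \cite{ZLH}. The use
of a segment in the $y$-direction to reach a general point goes back to \cite{LRT}. The
strategy of lifting singular curves to a more regular distribution, and then filling the
new coordinates by loops, is that of \cite{WZ}.

\subsection*{Organisation}

Section~\ref{sec:criterion} recalls the singularity criterion, and
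Section~\ref{sec:chains} contains the plane geometry. Section~\ref{sec:four} proves
Theorem~\ref{thm:A}, from which Section~\ref{sec:lifts} deduces
Corollary~\ref{cor:types} and Theorem~\ref{thm:D}. Sections~\ref{sec:six}
and~\ref{sec:five} prove Theorems~\ref{thm:B} and~\ref{thm:C}.

\section{Singular curves of Pfaffian systems}\label{sec:criterion}

The parameter of a curve is denoted by $\tau$, and derivatives in $\tau$ by a dot. Curves
of finite length are given Lipschitz parametrisations on $[0,1]$. The first lemma is the
easy half of the standard description of singular curves; see \cite{Hsu} and
\cite[Chapter~5]{Mont}.

\begin{lemma}[Singularity criterion]\label{lem:sing}
Let $\D$ be the common kernel of pointwise independent one-forms
$\omega_1,\dots,\omega_k$, and let $\gamma$ be horizontal. Suppose that
$\lambda_1,\dots,\lambda_k$ are absolutely continuous, do not all vanish at $\tau=1$, and
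satisfy
\begin{equation}\label{eq:abn}
\sum_i\bigl(\dot\lambda_i\,\omega_i+\lambda_i\,\iota_{\dot\gamma}d\omega_i\bigr)=0
\qquad\text{at }\gamma(\tau),\text{ for a.e. }\tau .
\end{equation}
Then $\gamma$ is singular.
\end{lemma}

\begin{proof}
Let $V$ be the variation field of a smooth family of horizontal curves through $\gamma$
with fixed initial point. Differentiating the horizontality conditions gives
$\frac{d}{d\tau}\omega_i(V)=d\omega_i(\dot\gamma,V)$. By \eqref{eq:abn}, the function
$\sum_i\lambda_i\omega_i(V)$ is constant, and it vanishes at $\tau=0$. So the nonzero
covector $\sum_i\lambda_i(1)\omega_i$ annihilates the image of the differential of the
endpoint map.
\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Let $\pi:M'\to M$ be a submersion with $d\pi(\D')\subset\D$, and let $\gamma$ be
horizontal for $\D'$. If $\pi\circ\gamma$ is singular, then so is $\gamma$.
\end{lemma}

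\begin{proof}
Horizontal variations of $\gamma$ project to horizontal variations of $\pi\circ\gamma$.
If their endpoint velocities filled $T_{\gamma(1)}M'$, the projected ones would fill
$T_{\pi(\gamma(1))}M$.
\end{proof}

\section{Balanced chains in the plane}\label{sec:chains}

Write $x=(s,w)\in\R^2$ and $\|x\|=\max\{|s|,|w|\}$.

\begin{definition}
An arc in $\R^2$ which is a graph over a nondegenerate interval of the $s$-axis is
\emph{balanced} if $\int sw\,ds=0$ along it. A \emph{balanced chain} is a finite or
infinite polygonal line whose edges are balanced.
\end{definition}

The mean of the product of the coordinates on the segment from $(s,w)$ to $(s',w')$ is
\begin{equation}\label{eq:mean}
\tfrac16\,(2sw+sw'+s'w+2s'w') .
\end{equation}
In particular, if $sw\ne0$ and $\alpha\ne1$, the segment from $(s,w)$ to
$(\alpha s,\beta w)$ is balanced exactly when
\begin{equation}\label{eq:hyperbola}
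(2\alpha+1)(2\beta+1)=-3 .
\end{equation}
We use the set of $42$ slopes
\[
\mathcal S:=\bigl\{\pm(4/3)^j:\ j\in\mathbb Z,\ |j|\le10\bigr\}.
\]

\begin{lemma}[Contraction]\label{lem:contract}
Every $x\ne0$ is joined to a point $x'$ with $\|x'\|\le\frac34\|x\|$ by a balanced chain
with at most two edges, whose slopes belong to $\mathcal S$ and whose points have norm at
most $\frac32\|x\|$.
\end{lemma}

\begin{proof}
Exchanging $s$ and $w$ preserves \eqref{eq:mean} and inverts slopes, and $\mathcal S$ is
closed under inversion. We may therefore assume $|w|\ge|s|$.

\emph{Case 1: $|w|\ge8|s|$.} Choose $c=\pm(4/3)^3$ so that $e:=cs/w\ge0$. Then
$e\le8/27<1/3$. The line of slope $c$ through $x$ consists of the points
\[
x'=\bigl((e+\beta-1)\,w/c,\ \beta w\bigr),\qquad\beta\in\R .
\]
For such a point, \eqref{eq:mean} equals $g(\beta)\,w^2/(6c)$, where
\[
g(\beta)=2e+e\beta+(e+\beta-1)(1+2\beta).
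\]
Since $g(0)=3e-1<0$ and $g(-\frac12)=\frac32e\ge0$, there is a root
$\beta\in[-\frac12,0)$. The corresponding segment is balanced, and
\[
\|x'\|\le\max\bigl\{\tfrac32\cdot\tfrac{27}{64},\ \tfrac12\bigr\}\,|w|\le\tfrac34\|x\|.
\]

\emph{Case 2: $1\le|q|<8$, where $q=w/s$.} Let $I$ be the part of the hyperbola
\eqref{eq:hyperbola} with $\alpha\in[-\frac32,-\frac54]$. On $I$ we have
$\beta\in[\frac14,\frac12]$, and the ratio $\mu=(1-\alpha)/(1-\beta)$ takes every value
in $[\frac{10}3,\frac92]$. The endpoints of this interval have ratio
$\frac{27}{20}>\frac43$.

For $(\alpha,\beta)\in I$ the segment from $x$ to $x_1=(\alpha s,\beta w)$ is balanced and
has slope $q/\mu$. We can thus choose it with a slope of the form $\pm(4/3)^j$ and of
absolute value in $[\frac29,\frac{12}5]$. The new ratio $q_1=q\beta/\alpha$ satisfies
$\frac16\le|q_1|\le\frac{16}5$.

For $(\alpha',\beta')\in I$ the segment from $x_1$ to
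$x'=(\beta'\alpha s,\ \alpha'\beta w)$ is balanced, because \eqref{eq:hyperbola} is
symmetric. Its slope is $q_1\mu'$. We can choose it of the form $\pm(4/3)^j$ and of
absolute value in $[\frac59,\frac{72}5]$. Both slopes lie in $\mathcal S$, since
$(4/3)^{10}>17$. Finally $|\beta'\alpha|\le\frac34$, $|\alpha'\beta|\le\frac34$ and
$\|x_1\|\le\frac32\|x\|$.
\end{proof}

Iterating the lemma, and stopping if the origin is reached, gives the following.

\begin{proposition}\label{prop:chain}
Every $x\ne0$ is joined to the origin by a finite or infinite balanced chain with slopes
in $\mathcal S$, whose vertices $x_0=x,x_1,x_2,\dots$ satisfy
$\|x_n\|\le2\,(3/4)^{n/2}\|x\|$.
\end{proposition}

\section{The four-dimensional structure}\label{sec:four}

\subsection{The coefficient}

Let $\varphi_0,\dots,\varphi_J$ be polynomials in one variable. Put
\[
N:=2J+3,\qquad s:=t^N .
\]
As $N$ is odd, $t\mapsto s$ is a homeomorphism of $\R$. Let $H_0,\dots,H_J$ be the Hermite
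interpolation polynomials of degree at most $2J+1$ with $H_j(i)=\delta_{ij}$ and
$H_j'(i)=0$ for $0\le i\le J$. Define
\begin{equation}\label{eq:a}
a(t,y):=\prod_{j=0}^J(y-jt)^2+N\sum_{j=0}^J\varphi_j(t^N)\,t^{N-1}H_j(y/t).
\end{equation}
This is a polynomial in $(t,y)$, monic of degree $N-1$ in $y$. On the line $y=jt$, which
we call \emph{branch $j$}, it satisfies
\begin{equation}\label{eq:branch}
a_y=0,\qquad a\,dt=\varphi_j(s)\,ds .
\end{equation}

In this section and the next we take $J=43$, so $N=89$, and
\begin{equation}\label{eq:data}
\varphi_0(s)=\varphi_1(s)=s,\qquad
\varphi_2,\dots,\varphi_{43}\ \text{the constants in }\mathcal S,\text{ in increasing order}.
\end{equation}
The distribution \eqref{eq:frame} is then the common kernel of
\[
\omega_1=dw-a\,dt,\qquad \omega_2=dz-\tfrac12sw^2\,ds .
\]
It is bracket-generating, since
\begin{equation}\label{eq:brackets}
\ad_Y^{88}X=88!\,\partial_w,\qquad
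\ad_{\partial_w}^2X=89\,t^{177}\partial_z,\qquad
\ad_X^{177}(t^{177}\partial_z)=177!\,\partial_z .
\end{equation}
By the \emph{length} of a horizontal curve we mean the length of its projection to the
$(t,y)$-plane.

\subsection{Admissible curves}

\begin{definition}
A horizontal curve of finite length is \emph{admissible} if the function
$\lambda(\tau):=-\int_0^\tau sw\,\dot s$ satisfies $\lambda(1)=0$, and $\lambda\,a_y=0$
along the curve.
\end{definition}

Reversals, finite concatenations and $z$-translates of admissible curves are admissible.

\begin{lemma}\label{lem:adm}
Admissible curves are singular.
\end{lemma}

\begin{proof}
We have $d\omega_1=-a_y\,dy\wedge dt$ and
$d\omega_2=-sw\,dw\wedge ds=-sw\,\omega_1\wedge ds$. Along a horizontal curve,
\[
\dot\lambda\,\omega_1+\lambda\,\iota_{\dot\gamma}d\omega_1+\iota_{\dot\gamma}d\omega_2
=(\dot\lambda+sw\,\dot s)\,\omega_1-\lambda\,a_y\,(\dot y\,dt-\dot t\,dy).
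\]
This vanishes for an admissible curve, so Lemma~\ref{lem:sing} applies with
$(\lambda_1,\lambda_2)=(\lambda,1)$.
\end{proof}

Segments in the $y$-direction are admissible, with $\lambda\equiv0$. It is therefore
enough to connect points of the hyperplane $\{y=0\}$. We label these by $[x,\zeta]$, where
\[
x=(s,w),\qquad \zeta:=z-\tfrac18s^2w^2 .
\]
Along every horizontal curve,
\begin{equation}\label{eq:zeta}
d\zeta=\tfrac14\,sw\,(w\,ds-s\,dw).
\end{equation}

\begin{lemma}[Lifting a balanced arc]\label{lem:arc}
Let a balanced arc from $x=(s,w)$ to $x'=(s',w')$ solve $dw/ds=\varphi_j(s)$, and let
$\kappa$ be the integral of the right side of \eqref{eq:zeta} along it. For every $\zeta$
there is an admissible curve from $[x,\zeta]$ to $[x',\zeta+\kappa]$ of length at most
$C(|s|^{1/N}+|s'|^{1/N})$, where $C$ is an absolute constant. If $\varphi_j$ is constant,
then $\kappa=0$.
\end{lemma}

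\begin{proof}
Let $t=s^{1/N}$ and $t'=(s')^{1/N}$, and take the horizontal lift of the broken line
\[
(t,0)\longrightarrow(t,jt)\longrightarrow(t',jt')\longrightarrow(t',0).
\]
By \eqref{eq:branch}, the middle piece projects onto the given arc, and $a_y=0$ on it.
The arc is balanced, so $\lambda=0$ on the first and last pieces. Hence the lift is
admissible. Its endpoint is given by \eqref{eq:zeta}, and the length bound is clear.

If $\varphi_j\equiv c$, then $k=w-cs$ is constant on the arc and $w\,ds-s\,dw=k\,ds$.
Thus $\kappa=\frac k4\int sw\,ds=0$.
\end{proof}

\begin{lemma}\label{lem:toaxis}
Every point $[x,\zeta]$ is joined to $[0,\zeta]$ by an admissible curve of length at most
$C\|x\|^{1/N}$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Lift the edges of the chain of Proposition~\ref{prop:chain} by Lemma~\ref{lem:arc}, and
concatenate the lifts. The resulting curve passes through the points $[x_n,\zeta]$. Its
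length is bounded by a constant times $\sum_n\|x_n\|^{1/N}$, hence by $C\|x\|^{1/N}$.

If the chain is infinite, the $(t,y)$-projection therefore extends to a Lipschitz curve on
a compact interval, ending at $(0,0)$. Its horizontal lift is obtained by integrating
first $w$ and then $z$. The lift is Lipschitz and ends at $\lim[x_n,\zeta]=[0,\zeta]$. The
continuous function $\lambda$ vanishes at the end of each lifted edge, and so at the
final time as well. The condition $\lambda a_y=0$ holds on each lifted edge and at the
final time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

In view of \eqref{eq:brackets} and Lemma~\ref{lem:adm}, the theorem follows from the next
proposition.

\begin{proposition}\label{prop:all}
Any two points of $\R^4$ are joined by an admissible curve. For every $\varepsilon>0$, the
points joined to the origin by admissible curves shorter than $\varepsilon$ form a
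neighbourhood of the origin.
\end{proposition}

\begin{proof}
For $\rho>0$ consider the arc
\[
w=\tfrac12s^2-\rho^2,\qquad0\le s\le2\rho ,
\]
from $x=(0,-\rho^2)$ to $x'=(2\rho,\rho^2)$. It solves $dw/ds=\varphi_0(s)$. It is
balanced, because $\int sw\,ds=\int_{-\rho^2}^{\rho^2}w\,dw=0$. Along its lift, $z$
increases by $\frac12\int_{-\rho^2}^{\rho^2}w^2\,dw=\rho^6/3$, while $\frac18s^2w^2$
increases by $\rho^6/2$. Hence $\kappa=-\rho^6/6$. Lemmas~\ref{lem:arc}
and~\ref{lem:toaxis} now give admissible curves
\[
[0,\zeta]\longrightarrow[x,\zeta]\longrightarrow[x',\zeta-\rho^6/6]
\longrightarrow[0,\zeta-\rho^6/6],
\]
whose total length tends to zero with $\rho$. Since $\rho$ and $\zeta$ are arbitrary, any
two points of the $z$-axis are joined by an admissible curve. Every point of $\R^4$ is
joined to the $z$-axis by a segment in the $y$-direction followed by a curve from
Lemma~\ref{lem:toaxis}. For points near the origin, all the curves used are short.
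\end{proof}

\section{Lifts to higher dimensions}\label{sec:lifts}

The two branches with $\varphi_0=\varphi_1$ provide explicit loops. For $\rho>0$, let
$\ell_\rho$ be the horizontal lift, starting at $(\rho,0,0,0)$, of the closed broken line
\[
(\rho,0)\longrightarrow(-\rho,0)\longrightarrow(-\rho,-\rho)
\longrightarrow(\rho,\rho)\longrightarrow(\rho,0)
\]
in the $(t,y)$-plane. In the $(s,w)$-plane it runs along the arc
$w=\frac12(s^2-\rho^{2N})$, $|s|\le\rho^N$, and then retraces it. This arc is balanced,
since $sw$ is odd in $s$. Hence $\ell_\rho$ is an admissible closed curve in $\R^4$, and
\begin{equation}\label{eq:loop}
\oint_{\ell_\rho}y\,t^{2i-1}\,dt=\frac{2\rho^{2i+1}}{2i+1}\qquad(i\ge1).
\end{equation}
By Proposition~\ref{prop:all} we can conjugate $\ell_\rho$ by an admissible curve to get
an admissible loop $\hat\ell_\rho$ based at the origin, with length tending to zero as
$\rho\to0$. The integrals \eqref{eq:loop} are unchanged.

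\subsection{Arbitrary rank and corank at least two}\label{sec:types}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
Let $k=n-r-2$. On $\R^4\times\R^k_v$ consider the fields
\[
X'=X+y\sum_{i=1}^kt^{2i-1}\partial_{v_i},\qquad Y=\partial_y .
\]
The brackets \eqref{eq:brackets} still produce $\partial_w$ and $\partial_z$. Modulo these
two fields, $\ad_{X'}^j[Y,X']$ is the $j$th $t$-derivative of
$\sum_it^{2i-1}\partial_{v_i}$. These derivatives span $\R^k$ at every point, so $X',Y$
are bracket-generating.

Horizontal lifts of admissible curves are singular, by Lemmas~\ref{lem:lift}
and~\ref{lem:adm}. The $v$-displacements along admissible loops at the origin form a
subgroup of $\R^k$. By \eqref{eq:loop} it contains a smooth curve whose tangent vectors
span $\R^k$. Sums of $k$ points of this curve fill an open set, so the subgroup is $\R^k$.
Together with Proposition~\ref{prop:all}, this joins any two points by the lift of an
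admissible curve.

For $r>2$, take the product with $\R^{r-2}$, add the new coordinate directions to the
distribution, and apply Lemma~\ref{lem:lift} once more.
\end{proof}

\subsection{Constant Tanaka symbol}\label{sec:symbol}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
\emph{Step 1: the structure.}
Give $t,y,w,z$ the weights $1,1,178,534$. Every monomial of $X$ and $Y$ has negative
weight, so $X,Y$ generate a nilpotent Lie algebra of step at most $534$. Both fields are
complete. Let $G$ be the free Carnot group of rank two and step $m\ge534$, with
left-invariant generators $\widetilde X,\widetilde Y$. By Palais' theorem \cite{Palais},
$G$ acts on $\R^4$ on the right, with these generators inducing $X,Y$. The action is
transitive by \eqref{eq:brackets}.

The stabiliser $H$ of the origin is connected, because $\R^4$ is simply connected. The
orbit map $\pi:G\to\R^4$ is a principal bundle for the left action of $H$. A Malcev basis
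through the Lie algebra $\mathfrak h$ of $H$ gives an analytic trivialisation
$G\cong H\times\R^4$ in which $e$ corresponds to $(e,0)$. Choose left-invariant fields
$E_1,\dots,E_p$ on $H$ whose classes form a basis of
$\mathfrak h/[\mathfrak h,\mathfrak h]$. For a constant $b$, to be fixed below, put
\[
X'=\widetilde X+b\,y\sum_{i=1}^pt^{2m+2i-1}E_i,\qquad \D'=\spn\{X',\widetilde Y\}.
\]
These two fields are $H$-invariant and project to $X,Y$.

The difference $X'-\widetilde X$ vanishes to order greater than $m$ at $e$. So the
brackets of $X',\widetilde Y$ that correspond to a basis of the free nilpotent Lie
algebra of step $m$ form a frame at $e$, and hence on a connected neighbourhood $U$ of
$e$. On $U$ the Tanaka symbol is therefore free nilpotent of step $m$. It remains to show
that short lifts of admissible curves from $e$ fill a neighbourhood of $e$. Such lifts
stay in $U$, and they are singular by Lemma~\ref{lem:lift}.

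\emph{Step 2: abelianised holonomy.}
The lift from $e$ of an admissible loop at the origin ends at an element of $H$, its
holonomy. Holonomies multiply under concatenation. Let $S_\varepsilon\subset H$ be the set
of holonomies of admissible loops shorter than $\varepsilon$. These sets shrink to
$\{e\}$ as $\varepsilon\to0$.

In $H/[H,H]\cong\R^p$ the holonomy is the integral of an analytic one-form along the
loop. By \eqref{eq:loop}, its value on $\hat\ell_\rho$ is
\[
h(\rho)=h_0(\rho)+b\,\Bigl(\frac{2\rho^{2m+2i+1}}{2m+2i+1}\Bigr)_{i=1}^p ,
\]
where $h_0$ is analytic near $\rho=0$ and independent of $b$. For all but finitely many
$b$, the Taylor coefficients of $h$ of orders $2m+2i+1$, $1\le i\le p$, are linearly
independent. Fix such a $b$. Then there are arbitrarily small $\rho_1^0,\dots,\rho_p^0>0$
at which the vectors $h'(\rho_i^0)$ are independent, and the sums
$\sum_i\bigl(h(\rho_i)-h(\rho_i^0)\bigr)$, with $\rho_i$ near $\rho_i^0$, fill a
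neighbourhood of $0$. Thus every $S_\varepsilon$ projects onto a neighbourhood of $0$ in
$H/[H,H]$.

\emph{Step 3: full holonomy.}
Let $H=H^1\supset H^2\supset\cdots$ be the lower central series. The class in
$H^j/H^{j+1}$ of a $j$-fold commutator is multilinear in the abelianised arguments, and
such classes span $H^j/H^{j+1}$. By Step~2, $S_\varepsilon\cap H^j$ projects onto a
neighbourhood of $0$ in $H^j/H^{j+1}$, for all $j$ and $\varepsilon$.

We claim that $S_\varepsilon\cap H^j$ is a neighbourhood of $e$ in $H^j$ for every
$\varepsilon$. This is trivial for large $j$. Suppose it holds for $j+1$, and let
$\varepsilon'<\varepsilon/2$. If $g\in H^j$ is close enough to $e$, there is
$g'\in S_{\varepsilon'}\cap H^j$ with $(g')^{-1}g\in H^{j+1}$. For $\varepsilon'$ small
and $g$ close to $e$, this element lies in $S_{\varepsilon/2}$. Hence
$g\in S_\varepsilon$, which proves the claim.

Finally, let $g\in G$ be close to $e$. By Proposition~\ref{prop:all}, a short admissible
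curve joins the origin to $\pi(g)$. Its lift ends at $k^{-1}g$, with $k\in H$ close to
$e$. Preceding it by a short loop with holonomy $k$ gives a short singular curve from $e$
to $g$.
\end{proof}

\section{A step-two structure in dimension six}\label{sec:six}

\subsection{The structure and its admissible curves}

Let $a$ and $s=t^N$ be defined by \eqref{eq:a} from a finite list of constants
$\varphi_j\equiv c_j$. The list will be chosen in Subsection~\ref{sec:proofB}. On $\R^6$
with coordinates $(t,y,w,\xi,\eta,z)$, let $\D$ be the common kernel of
\begin{equation}\label{eq:forms6}
\begin{gathered}
\omega_1=dw-a\,dt-t\,d\xi,\qquad \omega_2=dz-B\,ds-\eta\,d\xi,\\
B:=\tfrac12sw^2+w^5+\xi w-\eta w^7 .
\end{gathered}
\end{equation}
With $K:=B_\xi+tB_w$ we have
\[
d\omega_1=-a_y\,dy\wedge dt-dt\wedge d\xi,\qquad
d\omega_2=-(B_w\,\omega_1+K\,d\xi+B_\eta\,d\eta)\wedge ds-d\eta\wedge d\xi .
\]
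The forms $dt,dy,d\xi,d\eta$ are a coframe of $\D$, and we measure lengths by declaring
them orthonormal. The restriction of $d\omega_1$ to $\D$ never vanishes. It has no
$d\eta\wedge d\xi$ term, whereas that of $d\omega_2$ always has one. The two restrictions
are thus independent, and $\D$ has growth vector $(4,6)$ everywhere.

In this section, a horizontal curve of finite length is \emph{admissible} if there is an
absolutely continuous function $\lambda$, vanishing at both ends, such that
\begin{equation}\label{eq:adm6}
d\lambda=-B_w\,ds,\qquad d\xi=-B_\eta\,ds,\qquad d\eta=K\,ds-\lambda\,dt,\qquad
\lambda\,a_y=0
\end{equation}
along it. Segments in the $y$-direction are admissible, and so are reversals and finite
concatenations of admissible curves.

\begin{lemma}\label{lem:adm6}
Admissible curves are singular.
\end{lemma}

\begin{proof}
In $\dot\lambda\,\omega_1+\lambda\,\iota_{\dot\gamma}d\omega_1+\iota_{\dot\gamma}d\omega_2$
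the coefficients of $\omega_1$, $d\eta$, $d\xi$ and $dy$ are
\[
\dot\lambda+B_w\dot s,\qquad \dot\xi+B_\eta\dot s,\qquad
K\dot s-\dot\eta-\lambda\dot t,\qquad \lambda a_y\dot t .
\]
They vanish by \eqref{eq:adm6}. The coefficient of $dt$ is
$-\lambda a_y\dot y+\lambda\dot\xi-Nt^{N-1}(K\dot\xi+B_\eta\dot\eta)$. Since
$K\dot\xi+B_\eta\dot\eta=-\lambda B_\eta\dot t$, it equals
$\lambda(\dot\xi+B_\eta\dot s)=0$. Now apply Lemma~\ref{lem:sing}.
\end{proof}

As before put $\zeta=z-\frac18s^2w^2$. We label the points of $\{y=0\}$ by their
\emph{states} $q=(x,v)$, where $x=(s,w)$ and $v=(\xi,\eta,\zeta)$. For $r>0$ set
\[
\delta_r(x,v):=(rx,\ r^8\xi,\ r^2\eta,\ r^6\zeta).
\]

\subsection{Model moves}

Consider the $\R^3$-valued one-form on the $(s,w)$-plane
\[
\Theta:=\Bigl(w^7ds,\ \ w\,ds,\ \ w^5ds-\tfrac54w^4(w\,ds-s\,dw)\Bigr).
\]
It satisfies
\begin{equation}\label{eq:dTheta}
d\Theta=\bigl(7w^6,\ 1,\ -\tfrac52w^4\bigr)\,dw\wedge ds .
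\end{equation}

\begin{definition}
Let a balanced segment, of any slope, join two points $x,x'$ that are off the coordinate
axes. The corresponding \emph{model move} takes $(x,v)$ to $(x',v+\int\Theta)$, the
integral being taken along the segment.
\end{definition}

\begin{lemma}[Persistence]\label{lem:persist}
Let a model move of slope $c$ take $q$ to $q'$, and let $O'$ be a neighbourhood of $q'$.
There are a neighbourhood $O$ of $q$ and constants $r_0,L>0$, independent of the list
$c_0,\dots,c_J$, with the following property. If $c$ is in the list and $0<r\le r_0$,
then every state in $\delta_rO$ is joined to a state in $\delta_rO'$ by an admissible
curve of length at most $L(J+1)\,r^{1/N}$.
\end{lemma}

\begin{proof}
Let $c=c_j$. We move in the $y$-direction to branch $j$, follow it from $\lambda=0$ until
$\lambda$ vanishes again, and return to $y=0$. On the branch, $a_y=0$. We use $s$ as the
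independent variable, and set
\[
k=w-cs,\qquad \hat\eta=\eta+t\lambda,\qquad \hat\zeta=\zeta+\tfrac14k\lambda,\qquad
E=\xi-7(\hat\eta-t\lambda)w^6 .
\]
Note that $(\hat\eta,\hat\zeta)=(\eta,\zeta)$ whenever $\lambda=0$. By \eqref{eq:branch},
horizontality and \eqref{eq:adm6} are equivalent to
\begin{equation}\label{eq:ode}
\begin{gathered}
\frac{dw}{ds}=c+\bigl[tw^7\bigr],\qquad
\frac{d\lambda}{ds}=-sw-\bigl[5w^4+E\bigr],\qquad
\frac{d\xi}{ds}=w^7,\qquad \frac{d\hat\eta}{ds}=w,\\
\frac{d\hat\zeta}{ds}=w^5-\tfrac54kw^4
+\bigl[\xi w-\tfrac14kE+\tfrac14(\lambda-s^2w)\,tw^7\bigr].
\end{gathered}
\end{equation}
For the last equation we used $dz=(\frac12sw^2+w^5+\xi w)\,ds$, which gives
$d\zeta/ds=\frac14sw(k-stw^7)+w^5+\xi w$.

Rescale $s,w,\lambda,\xi,\hat\eta,\hat\zeta$ by $r,r,r^3,r^8,r^2,r^6$. For bounded
rescaled $s$ and small $r$, the function $t$ is continuous and satisfies $|t|\le1$,
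whatever $N$ is. After rescaling, the terms in square brackets are $O(r)$ on compact
sets, as are their derivatives in the unknowns, uniformly in $N$. The other terms are
unchanged.

Without the square brackets, the solution that starts at $q$ with $\lambda=0$ runs along
the segment of the model move and arrives at $q'$ with $\lambda=0$. There
$d\lambda/ds=-sw\ne0$, so $\lambda$ changes sign. Fix an $s$-interval extending slightly
beyond this point. By Gronwall's inequality, the rescaled solutions of \eqref{eq:ode}
converge uniformly on this interval to the model solution, as $r\to0$ and as the rescaled
initial state tends to $q$. By the intermediate value theorem, $\lambda$ then vanishes at
a rescaled state in $O'$. This determines $O$ and $r_0$.

Along the resulting curve $s$ is monotone and $|s|=O(r)$. Thus $t$ has variation
$O(r^{1/N})$ and $y$ has variation $O(Jr^{1/N})$. By \eqref{eq:adm6}, the variations of
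$\xi$ and $\eta$ are $O(r^{1/N})$.
\end{proof}

\begin{lemma}[Control of the model]\label{lem:model}
Let $x_*=(\frac34,\frac34)$. There is $R>0$ such that every state $(x,v)$ with
$x\in(0,\infty)^2$ is taken by finitely many model moves to a state $(x_*,v')$ with
$|v'|\le R$.
\end{lemma}

\begin{proof}
A model move multiplies the coordinates of $x$ by any pair $(\alpha,\beta)$ on the
hyperbola \eqref{eq:hyperbola} with $\alpha\beta\ne0$ and $\alpha\ne1$. Moves can be
reversed. For $\alpha\in(-2,-1)$, the curve $(\log|\alpha|,\log|\beta|)$ has bounded
nonconstant first coordinate and unbounded second coordinate, so it is not contained in a
line. These pairs therefore generate an open subgroup of $(\R^*)^2$, which must contain
$(0,\infty)^2$. Consequently any two points of the open positive quadrant are connected by
model moves.

The integrals of $\Theta$ along closed sequences of model moves based at $x_*$ form a
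subgroup $\Gamma\subset\R^3$. The quadrilateral with successive vertices
\[
(1,1),\qquad(-\tfrac32,\tfrac14),\qquad(-\tfrac38,-\tfrac38),\qquad(\tfrac14,-\tfrac32)
\]
has balanced edges, by \eqref{eq:hyperbola}. It is a simple closed curve, because two
opposite vertices lie on the diagonal and the other two lie on opposite sides of it. By
\eqref{eq:dTheta} and Green's theorem, all three components $A_1,A_2,A_3$ of
$\oint\Theta$ along it are nonzero.

Dilate the quadrilateral by $\rho>0$ and connect $(\rho,\rho)$ to $x_*$ by model moves.
This shows that $(\rho^8A_1,\rho^2A_2,\rho^6A_3)\in\Gamma$. These vectors span $\R^3$, so
$\Gamma$ contains a lattice, and every point of $\R^3$ is within some fixed distance $R$
of $\Gamma$. Now move $x$ to $x_*$, and then apply a suitable closed sequence of moves.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

Let
\[
Q:=[1,2]^2\times\{v\in\R^3:\ |v|\le2^9R\}.
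\]
The interior of $\delta_{1/2}Q$ contains $\{x_*\}\times\{|v|\le R\}$. By
Lemma~\ref{lem:model}, each $q\in Q$ is taken into this interior by a finite sequence of
model moves. Apply Lemma~\ref{lem:persist} to these moves, starting with the last. We get
a neighbourhood $O_q$ of $q$ such that, for small $r$, each state in $\delta_rO_q$ is
joined to a state in $\delta_{r/2}Q$ by an admissible curve. This requires only that the
slopes of the moves be in the list; the neighbourhood $O_q$ does not otherwise depend on
the list.

Finitely many of the $O_q$ cover $Q$. Let $c_0,\dots,c_J$ be all the slopes that occur in
the corresponding sequences. This fixes $N$, $a$ and the distribution \eqref{eq:forms6}.
There are now $r_1,C>0$ such that, for $0<r\le r_1$, every state in $\delta_rQ$ is joined
to a state in $\delta_{r/2}Q$ by an admissible curve of length at most $Cr^{1/N}$.

Apply this at the scales $r,r/2,r/4,\dots$ and concatenate. The resulting curve has length
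$O(r^{1/N})$ and converges to the origin. The function $\lambda=-\int B_w\,ds$ vanishes at
the end of each stage, and hence at the limit point. The completed curve is therefore
admissible. Reversing it and appending a segment in the $y$-direction, we reach from the
origin every point whose $(x,v)$-coordinates lie in $\delta_rQ$, by a singular curve of
length $O(r^{1/N})+|y|$. For each $\varepsilon>0$, a small $r$ and a small range of $y$
give a set with nonempty interior reached by curves shorter than $\varepsilon$.

This proves the theorem for $n=6$. For $n>6$, take the product with $\R^{n-6}$, add the
new coordinate directions to $\D$, and use Lemma~\ref{lem:lift}.\qed

\section{Equiregular distributions in dimension at most five}\label{sec:five}

We use the converse of Lemma~\ref{lem:sing} in its Hamiltonian form
\cite[Chapter~5]{Mont}. If $\gamma$ is singular, there is a nowhere vanishing absolutely
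continuous covector $\psi(\tau)\in\D^\perp$ along $\gamma$ with the following property.
In any local frame $X_i$ of $\D$, with $\dot\gamma=\sum_iu_iX_i$,
\begin{equation}\label{eq:ham}
\frac{d}{d\tau}\langle\psi,Z\rangle=\sum_iu_i\,\langle\psi,[X_i,Z]\rangle
\qquad\text{for every vector field }Z .
\end{equation}
Taking $Z=X_j$ shows that $\dot\gamma$ lies in the kernel of the skew form
$L_\psi(X_i,X_j)=\langle\psi,[X_i,X_j]\rangle$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $\D=TM$ there are no singular curves. Otherwise let $\gamma$ be a nonconstant singular
curve from $q_0$, parametrised with $\dot\gamma\ne0$ a.e. There are eight possible growth
vectors.

\emph{Growth $(2,3)$, $(3,4)$ or $(4,5)$.}
Up to a factor, $L_\psi$ depends only on the point, and it never vanishes. Suppose its
rank is constant. Then its kernel is the Cauchy characteristic distribution, which is
integrable, and $\gamma$ stays in the leaf through $q_0$, a null set. The rank can fail to
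be constant only for growth $(4,5)$. In that case the Pfaffian of $L_\psi$ is not
identically zero, and $\gamma$ stays in its zero set. This set is null by analyticity.

\emph{Growth $(3,5)$ or $(2,3,5)$.}
For growth $(3,5)$ put $F=\D^\perp$. For each nonzero $\psi\in F$ the form $L_\psi$ is
nonzero, so its kernel is a line. For growth $(2,3,5)$ the form $L_\psi$ must vanish, so
$\psi\in F:=(\D^2)^\perp$. Then \eqref{eq:ham} with $Z=[X_1,X_2]$ is a nontrivial linear
equation for $(u_1,u_2)$.

In both cases $F$ has rank two, and the direction of $\dot\gamma$ is a smooth function of
$\psi\in F\setminus0$. By \eqref{eq:ham}, $\psi$ follows a smooth line field on
$F\setminus0$. The leaves through the fibre over $q_0$ are covered by countably many
smooth images of three-dimensional manifolds. Their projection to $M$ is null.

\emph{Growth $(2,3,4)$ or $(2,3,4,5)$.}
There is a unique line field in $\D$ whose sections $Y$ satisfy $[Y,\D^2]\subset\D^2$.
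Complete such a $Y$ to a local frame $X,Y$, and put $Z_0=Y$, $Z_{k+1}=[X,Z_k]$. The Jacobi
identity gives $[Y,Z_2]=[X,[Y,Z_1]]\in\D^3$. Hence, for all $k\ge0$,
\[
[Y,Z_k]\in\D^{k+1},\qquad \D^{k+1}=\spn\{X,Z_0,\dots,Z_k\}.
\]
Write $\dot\gamma=uX+u'Y$ and let $T=\{u\ne0\}$. Suppose that $\psi$ annihilates
$\D^{k+1}$ a.e.\ on $T$, as it does for $k=0$. Then the derivative of
$\langle\psi,Z_k\rangle$ vanishes a.e.\ on $T$, and \eqref{eq:ham} gives
$\langle\psi,Z_{k+1}\rangle=0$ a.e.\ on $T$. By induction $\psi=0$ a.e.\ on $T$, so $T$ is
null. Thus $\gamma$ stays in one leaf of the line field.

\emph{Growth $(3,4,5)$.}
The bracket $\D\times\D\to\D^2/\D$ has a one-dimensional kernel, spanned locally by a
Cauchy characteristic field $W$. So $\D$ is locally the product of a distribution of
growth $(2,3,4)$ with a line. The preceding argument, with $X,Y$ chosen to commute with
$W$, shows that $\gamma$ is tangent to $\spn\{W,Y\}$. This plane field is globally defined
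and integrable, so $\gamma$ stays in one two-dimensional leaf.
\end{proof}

\end{document}
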